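# Integrable couplings of spinor Bose–Einstein condensates and uniqueness of solutions below $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-dimensional Gross–Pitaevskii model with hyperfine spin $F$ is considered for every integer $F\ge1$ and all couplings that are attractive in the channel of maximal spin. For $-1/2<s<0$ we prove that its flow extends continuously to data in $H^s$, with values in distributions, if and only if it is the Manakov model or the model of **BD.I** type. For all other couplings and every $s<0$, each datum in a dense subset of $H^s$ has a continuum of solutions, all of them limits of Schwartz solutions. The first part uses the fundamental analytic solutions of the Lax operator. The second uses an infinite chain of colliding wave packets.

*Keywords:* Bose–Einstein condensates, integrable systems, non-uniqueness

## 1. Introduction

In one dimension, a condensate of atoms with integer spin $F$ has an order parameter $\Phi(x,t)\in\mathbb C^{2F+1}$ obeying the multicomponent nonlinear Schrödinger (MNLS) equation
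$$
i\Phi_t=\frac{\delta E_{\rm GP}}{\delta\Phi^*},\qquad
E_{\rm GP}=\int_{\mathbb R}\Big(|\Phi_x|^2+\frac12\sum_{S=0,2,\dots,2F}g_S\,|\mathsf P_S(\Phi\otimes\Phi)|^2\Big)dx. \tag{1}
$$
Here $\mathsf P_S$ projects onto total spin $S$ and the $g_S$ are real. We assume $g_{2F}<0$, which is the condition for fully polarized bright solitons to exist. Two choices of couplings are known to have Lax pairs [1,2,3]:
$$
\textbf{(M)}\ \ g_0=g_2=\dots=g_{2F},\qquad
\textbf{(BD.I)}\ \ g_2=\dots=g_{2F},\quad g_0=-\tfrac{2F-1}{2}\,g_{2F}.
$$
The second was applied to $F=1$ condensates in [4]. Gerdjikov, Kostov and Valchev [5] identified it with a special $F=2$ condensate, set up its inverse scattering problem and constructed solitons. In their notation $g_4=c_0+4c_2$, $g_2=c_0-3c_2$ and $g_0=c_0-6c_2+5c_4$, and their model is $(c_0,c_2,c_4)=(-2,0,1)$.

Integrable cubic systems have been singled out by algebraic tests based on higher integrals and symmetries, by Zakharov and Schulman [6], Svinolupov [7] and Masaki [8]. These tests do not decide whether the Cauchy problem distinguishes the couplings. In $L^2$ it does not, since Tsutsumi's proof of global well-posedness [9] applies to all of them.

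For small negative $s$, a priori bounds and weak solutions in $H^s$ were obtained without integrability in [10,11]. The authors of [10] note that their arguments also cover non-integrable systems. Uniqueness was left open. Harrop-Griffiths, Killip and Vişan [12] then proved well-posedness of the scalar equation for $s>-1/2$, and remarked that this phenomenon appears to be a feature of integrable systems.

The purpose of this paper is to prove that, for every $F$, determinism below $L^2$ characterizes the couplings (M) and (BD.I). This extends the result of [5] to rough data and supplies its converse. Section 2 contains the statements. Section 3 treats the integrable cases by the inverse scattering method. Section 4 describes the collision with a fast wave packet, and Section 5 the amplification of its effect. In Section 6 these are combined into non-unique solutions.

## 2. MNLS equations for spin $F$ and their integrable cases

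**Theorem 1.** *Let $F\ge1$, $g_{2F}<0$ and $-1/2<s<0$. The following are equivalent.*

*(a) The couplings are (M) or (BD.I).*

*(b) Whenever Schwartz data converge in $H^s$, the corresponding solutions of (1) converge in distributions at every time.*

Put $u=\sqrt{-g_{2F}}\,\Phi$ and $G=\sum\gamma_S\mathsf P_S$, where $\gamma_S=g_S/g_{2F}$. Then (1) becomes
$$
\mathcal Du+\mathcal N(u)=0,\qquad \mathcal D=i\partial_t+\partial_x^2,\qquad \mathcal N(u)=\{u,u,u\}, \tag{2}
$$
where $\langle\{a,b,c\},d\rangle=\langle G(a\otimes c),b\otimes d\rangle$. Scalar products are linear in the first argument.

More generally, we allow any Hermitian $G$ with $G(a\otimes c)=G(c\otimes a)$. Define a linear map $B$ on matrices, and the density matrix of a function $w$, by
$$
B(ab^\dagger)=\{a,b,\cdot\},\qquad \rho[w]=\int ww^\dagger\,dx .
$$
The map $B$ preserves Hermiticity. The condition responsible for non-uniqueness is:

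**(A)** There are orthonormal vectors $e,f$ and a real $\beta\notin\{0,1\}$ with $G(e\otimes e)=e\otimes e$ and $2\{e,e,f\}=\beta f$.

**Theorem 2.** *Assume (A) and let $s<0$. For each $u_0$ in a dense subset of $H^s$, equation (2) has a continuum of distributional solutions with $u(0)=u_0$ in*
$$C([0,1];H^s)\cap L^6_{\rm loc}(\mathbb R\times[0,1]).$$
*Each of them is a limit of Schwartz solutions in this space.*

Interlacing the approximations of two different solutions contradicts (b). Hence (b)$\Rightarrow$(a) follows from Theorem 2 and the next lemma.

**Lemma 1.** *If the couplings are neither (M) nor (BD.I), then (A) holds.*

*Proof.* Take $e=|F\rangle$. The operator $2\{e,e,\cdot\}$ is diagonal in the weight basis $|m\rangle$. Put $w_{S,m}=|\mathsf P_S(e\otimes|m\rangle)|^2$. For $m<F$ these numbers sum to $1/2$ over even $S$, so the eigenvalues satisfy
$$
\beta_m-1=2\sum_S(\gamma_S-1)w_{S,m}.
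$$
Also $w_{S,m}=0$ for $S<F+m$.

Let $S$ be the largest index with $\gamma_S\ne1$, and let $m=S-F$. The unit highest vector $\sum_jz_j|F-j\rangle\otimes|m+j\rangle$ of spin $S$ has $z_0\ne0$, because the raising operator determines $z_{j+1}$ from $z_j$. Thus $\beta_m-1=2(\gamma_S-1)|z_0|^2\ne0$.

If $S\ge2$, one application of the lowering operator gives $w_{S,m-1}=\frac12(2F-S+1)w_{S,m}$. Therefore
$$\beta_{m-1}-1=\tfrac12(2F-S+1)(\beta_m-1).$$
The factor is at least $3/2$. So $\beta_m$ and $\beta_{m-1}$ differ from each other and from $1$, and one of them is nonzero.

If $S=0$, then $\beta_{-F}=1+2(\gamma_0-1)/(2F+1)$, which vanishes only for (BD.I). ∎

## 3. Inverse scattering method for rough potentials

Here we prove (a)$\Rightarrow$(b). Both integrable models are standard reductions of the matrix equation
$$
iQ_t+Q_{xx}+2QQ^\dagger Q=0. \tag{3}
$$
For (M) take $Q=u^T/\sqrt2$. For (BD.I), in a real basis of the spin representation, $\mathcal N(u)=|u|^2u-\frac12(u^Tu)\bar u$. Take $Q=\frac12\sum u_j\Gamma_j$ with Hermitian matrices satisfying $\Gamma_j\Gamma_k+\Gamma_k\Gamma_j=2\delta_{jk}$.

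**Lemma 2.** *Let $-1/2<s'<s<0$. Let $Q_n,\tilde Q_n$ be Schwartz solutions of (3) whose data have the same limit in $H^s$. Then $Q_n(t)-\tilde Q_n(t)\to0$ in $H^{s'}_{\rm loc}$ for every $t$.*

Applying this to any two subsequences gives (b).

*Proof.* The Lax pair is
$$
\chi_x=(-i\lambda J+\mathcal Q)\chi,\qquad
\chi_t=\big(-2i\lambda^2J+2\lambda\mathcal Q+iJ(\mathcal Q_x-\mathcal Q^2)\big)\chi,
$$
with $J=\mathrm{diag}(1,-1)$ and $\mathcal Q=\begin{pmatrix}0&Q\\-Q^\dagger&0\end{pmatrix}$ in block form. For $\operatorname{Im}\lambda>0$, write the fundamental analytic solution as $\chi=\xi e^{-i\vartheta J}$, where $\vartheta=\lambda x+2\lambda^2t$. The first block column of $\xi$ solves
$$
m_1=1+\int_{-\infty}^xQm_2,\qquad m_2=-(\partial_x-2i\lambda)^{-1}(Q^\dagger m_1). \tag{4}
$$
The second is normalized in the same way at $+\infty$.

Since $(m^\dagger m)_x=-4\operatorname{Im}\lambda\;m_2^\dagger m_2$, the first block column has norm at most $1$. The same holds for the second. The analytic function $a(\lambda)=\det\xi=\det m_1(+\infty)$ is independent of $x$ and $t$, and $|a|\le1$.

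i) *Estimates for $\xi$.* Let $H^{s+1}_{\rm ul}$ be the uniformly local Sobolev space. As $s>-1/2$, we have $H^{s+1}\cdot H^s\subset H^s$. A partition of unity and the Cauchy–Schwarz inequality give
$$
\|Q^\dagger m_1\|_{H^s}\lesssim\|Q\|_{H^s}\|m_1\|_{H^{s+1}_{\rm ul}},\qquad
\Big\|\int_{-\infty}^xQm_2\Big\|_{H^{s+1}_{\rm ul}}\lesssim\|Q\|_{H^s}\|m_2\|_{H^{s+1}}.
$$
So the Neumann series for (4) converges for small $Q\in H^s$ at the three points $\lambda=\omega\in\{e^{i\pi/6},i,e^{5i\pi/6}\}$. There $\xi\in H^{s+1}_{\rm ul}$ is a Lipschitz function of $Q$.

The scaling $Q_\kappa=\kappa^{-1}Q(\cdot/\kappa)$ moves $\lambda=\kappa\omega$ to $\omega$. For $\kappa\ge1$ it satisfies $\|Q_\kappa\|_{H^s}\le\kappa^{-s-1/2}\|Q\|_{H^s}$. We may therefore assume that all the data are small. For small $Q$,
$$
\sup_x|\xi(x,\kappa\omega)-1|\lesssim\kappa^{-s-1/2}\|Q\|_{H^s},\qquad\kappa\ge1. \tag{5}
$$

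ii) *A priori bound.* We follow [13,14]. The same series gives
$$
-\log|a(i\kappa)|=\int\frac{2\kappa|\hat Q(\zeta)|^2}{4\kappa^2+\zeta^2}\,d\zeta+O\big(\kappa^{-2-4s}\|Q\|_{H^s}^4\big).
$$
Multiply by $\kappa^{1+2s}$ and sum over $\kappa=1,2,4,\dots$. The result is conserved, and is comparable to $\|Q\|_{H^s}^2$ while this norm is small. By continuity the solutions remain small, so (5) holds at all times.

iii) *Comparison.* Fix $(x,t)$. Let $\Psi_n(\lambda)$ be the propagator of the Lax pair from $(0,0)$ to $(x,t)$. It is entire and satisfies $\Psi_n(\bar\lambda)^\dagger=\Psi_n(\lambda)^{-1}$. In the upper half-plane $\Psi_n=\xi_n(x,t)e^{-i\vartheta J}\xi_n(0,0)^{-1}$, so
$$
\log\|\Psi_n^{\pm1}\|\le C(1+|\lambda|^2)-\log|a_n(\lambda)| .
$$
The function $-\log|a_n|$ is nonnegative and superharmonic, and its value at $i$ is bounded. The mean value inequality, after a Cayley transform, gives
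$$\int_{\mathbb C_+}-\log|a_n|\;|\lambda+i|^{-4}\,dA\lesssim1 .$$
Now average the subharmonic function $\log\|\Psi_n^{\pm1}\|$ over the disc of radius $1+|\lambda|$ about $\lambda$. This yields $\log\|\Psi_n^{\pm1}(\lambda)\|\le C(1+|\lambda|^2)$ on $\mathbb C$, uniformly in $n$.

Hence $H_n=\Psi_n\tilde\Psi_n^{-1}$ is a normal family, and every limit $H$ is entire of order at most $2$. At $\lambda=\kappa\omega$ we have $\xi_n(0,0)^{-1}\tilde\xi_n(0,0)\to1$, so
$$H_n-\xi_n(x,t)\tilde\xi_n(x,t)^{-1}\to0 .$$
By (5), $H\to1$ along the three rays, and by symmetry along their conjugates. Consecutive rays make the angle $\pi/3<\pi/2$. The Phragmén–Lindelöf and Liouville theorems give $H\equiv1$, much as in proofs of the Borg–Marchenko theorem [15].

Thus $\xi_n(x,t,i)-\tilde\xi_n(x,t,i)\to0$ for each $x$. By compactness it also tends to zero in $H^{s'+1}_{\rm loc}$. The formula $Q^\dagger=-(\partial_xm_2+2m_2)m_1^{-1}$ at $\lambda=i$ finishes the proof. ∎

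## 4. Collision with a fast wave packet

We return to a general equation (2). Write $\|\cdot\|$ for the $L^2_x$ norm and $D=-i\partial_x$. On the time interval $[0,1]$ set
$$\|v\|_*=\|v\|_{L^\infty_tL^2_x}+\|\mathcal Dv\|_{L^1_tL^2_x}.$$
The Strichartz estimates, the Ozawa–Tsutsumi identity [16] and Duhamel's formula give
$$
\|v\|_{L^4L^\infty}+\|v\|_{L^6L^6}\lesssim\|v\|_*,\qquad
\big\||D|^{1/2}(vw^\dagger)\big\|_{L^2L^2}\lesssim\|v\|_*\|w\|_*. \tag{6}
$$
If the spectra of $v$ and $w$ are at distance $d$, it follows that $\||v||w|\|_{L^2L^2}\lesssim d^{-1/2}\|v\|_*\|w\|_*$. On a time interval $I'$, Hölder's inequality gives
$$
\|\mathcal N(v)-\mathcal N(w)\|_{L^1L^2}\lesssim|I'|^{1/2}\big(\|v\|^2_{L^4L^\infty}+\|w\|^2_{L^4L^\infty}\big)\|v-w\|_{L^\infty L^2}. \tag{7}
$$
Suppose $\mathcal Dv+\mathcal N(v)=E$ and $\|v(0)\|+\|E\|_{L^1L^2}\le M$, where $M\ge1$. Then $\|v(t)\|\le M$. Using (6) and (7) on intervals of length $cM^{-4}$, we obtain
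$$\|v\|_*\lesssim M^5. \tag{8}$$

Fix an even smooth function $0\le\varphi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $N$ be large and put
$$R=N^{1/100},\qquad \Lambda=R^{1/16},\qquad \sigma=N^{-1/2},\qquad I=[\tau-\sigma,\tau+\sigma]\subset[0,1].$$
*Negligible* means $O(N^{-j})$ for every $j$. A function with polynomially bounded norm is a *$(\nu,R')$-packet* at time $t$ if it is negligible in $L^2$ outside $|x-2\nu(t-\tau)|\le R'$, and its Fourier transform is negligible in $L^2$ outside $|\zeta-\nu|\le R'$.

For $\nu\in\{0,N\}$ and $R'$ comparable to $R$, define
$$
\Pi^\nu_{R'}=e^{i(t-\tau)\partial_x^2}\,\varphi\Big(\frac{D-\nu}{R'}\Big)\varphi\Big(\frac x{R'}\Big)\,e^{-i(t-\tau)\partial_x^2}.
$$
These operators commute with $\mathcal D$. For $|t|\le1$, integration by parts shows that the kernel of $e^{it\partial_x^2}\varphi(D/R')$ is $O(R'(R'|x|)^{-j})$ when $|x|\ge5R'$. With Galilean invariance this gives two facts.

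* (P1) $\Pi^\nu_{R'}g$ has spectrum in $|\zeta-\nu|\le2R'$. It is negligible in $L^2\cap L^\infty$ outside $|x-2\nu(t-\tau)|\le7R'$.
* (P2) Up to negligible errors, a $(\nu,7R')$-packet is fixed by $\Pi^\nu_{50R'}$ and annihilated by $\Pi^{N-\nu}_{50R'}$.

**Lemma 3.** *Let $\mathcal Dv+\mathcal N(v)=E$ with $\|E\|_{L^1L^2}\le N^{-2}$ and $\|v\|_*\le\Lambda$. Suppose that $v(0)$ is within $N^{-2}$ of the sum of a $(0,R)$-packet and an $(N,R)$-packet. Put*
$$R_*=50^{500}R,\qquad \ell=\Pi^0_{R_*}v,\qquad h=\Pi^N_{R_*}v,\qquad P=\varphi(8D/N),$$
*and let $E'=\mathcal DPv+\mathcal N(Pv)$. For large $N$,*
$$
\|v-\ell-h\|_*+\|E'\|_{L^1L^2}\le N^{-9/10},\qquad \|E'\|_{L^1([0,1]\setminus I;L^2)}\le N^{-6/5}, \tag{9}
$$
$$
\Big\|-i\int_Ie^{i(\tau+\sigma-t)\partial_x^2}E'\,dt-\frac iNB\big(\rho[h(\tau-\sigma)]\big)Pv(\tau-\sigma)\Big\|\le N^{-6/5}. \tag{10}
$$

Thus the fast packet rotates the spin of the slow one by a constant matrix. No stability of either packet is assumed.

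*Proof.* i) *Localization.* Put $R_j=50^jR$ and $\mathcal A_j=1-\Pi^0_{R_j}-\Pi^N_{R_j}$. Decompose $v=\ell_j+h_j+r_j$ accordingly, with $r_j=\mathcal A_jv$. Let
$$C(a,b,c)=\mathcal A_{j+1}\{a,b,c\}-\{a,b,\mathcal A_{j+1}c\}.$$
Then $\mathcal Dr_{j+1}+B(vv^\dagger)r_{j+1}=\mathcal A_{j+1}E-C(v,v,v)$. The potential is Hermitian, with $L^1L^\infty$ norm $O(\Lambda^2)$. Hence
$$\|r_{j+1}\|_*\lesssim\Lambda^2\big(N^{-2}+\|C(v,v,v)\|_{L^1L^2}\big).$$

By Fourier inversion, $\Pi^\nu_{R_{j+1}}$ is a superposition of modulations $e^{i\eta x}$ composed with translations by $y+2\eta(t-\tau)$. The weights have bounded integral and decay rapidly on the scale $|y|+|\eta|\sim R^{-1}$. Modulations commute with $\mathcal V=B(ab^\dagger)$, and
$$\|\mathcal V(\cdot-y)-\mathcal V\|\lesssim|y|^{1/2}\||D|^{1/2}\mathcal V\| .$$
So (6) gives
$$\|C(a,b,c)\|_{L^1L^2}\lesssim R^{-1/2}\|a\|_*\|b\|_*\|c\|_*.$$
The terms of $C(v,v,v)$ containing $r_j$ are therefore $O(R^{-1/2}\Lambda^2\|r_j\|_*)$.

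By (P1) and (P2), $C(\ell_j,\ell_j,\ell_j)$ and $C(h_j,h_j,h_j)$ are negligible. The mixed terms in $\ell_j,h_j$ are negligible unless $|t-\tau|\lesssim R/N$. By Bernstein's inequality they contribute $O(R^2\Lambda^3/N)$. Altogether
$$\|r_{j+1}\|_*\lesssim R^{-1/4}\|r_j\|_*+R^3/N .$$
After $500$ steps, $r=v-\ell-h$ satisfies $\|r\|_*\lesssim R^3/N$.

ii) *The equation for $Pv=\ell+Pr$.* Inspection of spectra gives $P\mathcal N(\ell+h)=\mathcal N(\ell)+2\{h,h,\ell\}$. We estimate the other terms of $P\mathcal N(v)-\mathcal N(Pv)$ in $L^1L^2$.

* Terms at least quadratic in $r$ are $O(\Lambda\|r\|_*^2)$.
* Terms with factors $\ell,\ell,r$ form commutators with $P$, whose kernel is real. They are $O(N^{-1}R^2\Lambda^2\|r\|_*)$.
* Terms with factors $\ell,h,r$ are $O(N^{-1/2}\Lambda^2\|r\|_*)$ by (6).
* Terms with factors $h,h,r$ obey the same bound. The part of $r$ with $|\zeta-N|\le N/2$ gives a product annihilated by $P$, and the rest is separated in frequency from $h$.

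Consequently $E'=-2B(hh^\dagger)\ell+O_{L^1L^2}(R^4N^{-3/2})$. The main term is negligible unless $|t-\tau|\lesssim R/N$, and its norm is $O(R^3/N)$. This proves (9).

iii) *The rotation.* Write $h=e^{i(Nx-N^2t)}w(x-2N(t-\tau),t)$. By (7), $w$ and $\ell$ vary on $I$ by
$$O(\sigma R^2\Lambda+\sigma^{1/2}\Lambda^3)=O(RN^{-1/4})$$
in $L^2$. Freeze both at time $\tau-\sigma$, and replace the propagator in (10) by $1$. The integrand has spectrum in $|\zeta|\lesssim R$ and lives for a time $O(R/N)$, so the total error is $O(R^4N^{-5/4})$.

For $|x|\le7R_*$, the integral over $I$ of the frozen $ww^\dagger(x-2N(t-\tau))$ equals $\rho[h(\tau-\sigma)]/(2N)$, up to a negligible error. Replacing $\ell$ by $Pv$ costs $O(R^4N^{-2})$. This proves (10). ∎

## 5. Amplification of a spin rotation

From now on (A) is assumed. It implies $\{e,z,e\}=\langle e,z\rangle e$. Hence the Hermitian matrix
$$X=\frac2\beta B(fe^\dagger+ef^\dagger)$$
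satisfies $Xe=f$. We construct a packet in which a tiny rotation by $X$ excites the modulational instability and changes $\rho$ by a much larger amount. The use of approximate solutions of high order follows Grenier [17].

Fix an integer $m$. Let $\delta$ be small and let $\delta^{m-2}\le\varepsilon\le\delta^{10}$. Define $T$ and $f'$ by
$$
\frac{(1-\beta)^2}{2\sqrt2}\,\varepsilon e^T=2\delta^3,\qquad f'=e^{i(\beta-2)T-i\pi/4}f .
$$
In the rest of the paper, $O(\cdot)$ may include powers of $\log(1/\delta)$. All bounds are uniform in the phase of $f$.

**Lemma 4.** *There are smooth functions $W,V$, supported in $|x|\le2\delta^{-3}$, with the following properties. For $-1\le a\le1$ and $0\le t\le T$, every $x$-derivative of $Z_a=W+\varepsilon aV$ is $O(1)$, and*
$$
Z_a=\varphi e^{i\varphi^2t}e+O(\delta),\qquad\varphi=\varphi(\delta^3x), \tag{11}
$$
$$
\|Z_a(0)-(1+i\varepsilon aX)W(0)\|=O(\varepsilon\delta^{3/2}),\qquad
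\|\mathcal DZ_a+\mathcal N(Z_a)\|=O(\varepsilon\delta^{3/2}e^t), \tag{12}
$$
$$
\rho[Z_a(T)]=\rho[W(T)]+2a\delta^2(f'e^\dagger+ef'^\dagger)+O(\delta^3). \tag{13}
$$

*Proof.* Use the variables $y=\delta^3x$ and $\theta=x$. Fix a real $\psi\in C_c^\infty(-1,1)$ with $\int\psi^2=1$. Let $\mathcal P$ be the class of trigonometric polynomials in $\theta$ whose coefficients are smooth in $(y,t)$ and satisfy:

* they are supported in $|y|\le2$, and in $\operatorname{supp}\psi$ for nonconstant harmonics;
* they and all their derivatives grow at most polynomially as $t\to+\infty$.

i) *The background.* Put
$$U_0=\varphi(y)e^{i\varphi^2t}e,\qquad U_1=\psi(y)e^{i(\beta-1)t}\cos\theta\,f,\qquad \mathcal M=i\partial_t+\partial_\theta^2+\mathcal N'(U_0).$$
Then $\mathcal MU_1=0$. Write a function as $e^{i\varphi^2t}(pe+z)$ with $z\perp e$. In these coordinates $\mathcal M$ acts by
$$
p\mapsto ip_t+p_{\theta\theta}+\varphi^2(p+\bar p),\qquad
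z\mapsto iz_t+z_{\theta\theta}+\varphi^2(2\{e,e,z\}-z).
$$
Each harmonic of $z$ evolves unitarily, and the constant harmonic of $p$ has a nilpotent generator. On $\operatorname{supp}\psi$, the $n$-th harmonic of $p$ has constant coefficients and exponents $\pm n\sqrt{2-n^2}$. The only growing mode is thus $n=1$, with exponent $1$.

It follows that any equation for $\mathcal M$ with right-hand side in $\mathcal P$ has a solution in $\mathcal P$. One integrates the growing mode from $t=+\infty$ and all other modes from $t=0$.

Substitute $W=\sum_{j=0}^m\delta^jU_j$ into (2), with $\partial_x=\partial_\theta+\delta^3\partial_y$. Solving successively for $U_2,\dots,U_m\in\mathcal P$ leaves a pointwise residual $O(\delta^{m+1})=O(\varepsilon\delta^3)$.

ii) *The linear response.* Let $V=V_0+\delta V_1+\delta^2V_2$ solve the linearization about $W$ through order $\delta^2$, with $V_j(0)=iXU_j(0)$. Derivatives in $y$ do not enter at these orders. We use
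$$\mathcal N''(U)[b,c]=2\big(\{b,c,U\}+\{c,b,U\}+\{b,U,c\}\big).$$

First, $V_0=i\varphi e^{i\beta\varphi^2t}f\in\mathcal P$.

Next, $\mathcal MV_1=-\mathcal N''(U_0)[U_1,V_0]$. The part of $V_1$ orthogonal to $e$ lies in $\mathcal P$. Its $e$-component is $e^{it}\psi\cos\theta\;q(t)$, where
$$iq'+\bar q=2\beta\sin t,\qquad q(0)=i .$$
The solution is $q=(1-\beta)(\sinh t+i\cosh t)+\beta(\sin t+i\cos t)$. With $c=(1-\beta)/2$, we obtain
$$V_1\equiv c(1+i)e^{t+it}\psi\cos\theta\;e\pmod{\mathcal P}.$$

Finally, modulo $\mathcal P$,
$$\mathcal MV_2\equiv-\mathcal N''(U_0)[U_1,V_1]\equiv-2c\beta\,e^{t+i(\beta-1)t}\psi^2\cos^2\theta\;f .$$
So $V_2\in\mathcal P+e^t\mathcal P$. Modulo $\mathcal P$, its mean over $\theta$ is
$$-\tfrac12c\beta(1-i)e^{t+i(\beta-1)t}\psi^2f .$$

The linearized residual of $V$ is $O(\delta^3e^t)$ pointwise. The terms nonlinear in $\varepsilon V$ are $O(\varepsilon^2e^{2t})=O(\varepsilon\delta^3e^t)$. The support has length $O(\delta^{-3})$, so (11) and (12) follow.

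iii) *The density matrix.* In $\int(VW^\dagger+WV^\dagger)\,dx$, the nonconstant harmonics contribute $O(\delta^je^t)$ for every $j$. The growing part of the mean first appears at order $\delta^2$. It comes from $V_2U_0^\dagger+U_1V_1^\dagger$ and the adjoint. The first of these expressions has growing mean
$$\tfrac12c(1-\beta)(1-i)e^{t+i(\beta-2)t}\psi^2fe^\dagger .$$
At $t=T$ the integral therefore equals
$$\sqrt2\,c^2\delta^{-1}e^T(f'e^\dagger+ef'^\dagger)+O(e^T+\delta^{-3}).$$
Multiply by $\varepsilon a$ and use $\varepsilon^2\|V\|^2=O(\delta^5)$ to obtain (13). ∎

## 6. Chains of packets and non-unique solutions

We now prove Theorem 2. Packet $k+1$ will rotate packet $k$, which amplifies the rotation and passes it to packet $k-1$. The idea that uncertainty can travel from infinitely small scales in finite time goes back to Lorenz [18]. A different cascade gives non-uniqueness for the Navier–Stokes equations in [19].

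### 6.1. The initial data

Fix $u_*\in C_c^\infty$. Put $A=\max(10^5,6/|s|)$ and $m=\lceil100A^2\rceil$. Choose $\delta_1$ sufficiently small in terms of $G,s,u_*$, and set
$$
N_k=\delta_k^{-A},\qquad\delta_{k+1}=N_k^{-100},\qquad\mu_k=\delta_k^{-7},\qquad
\varepsilon_k=\frac{|\beta|\,\delta_{k+1}^{-5}}{2N_{k+1}} .
$$
Apply Lemma 4 with $\delta_k,\varepsilon_k$ and a unit multiple $f_k$ of $f$. Denote the resulting objects by $W_k,Z_{k,a},X_k,T_k,f_k'$. Choose the phases successively so that $f'_{k+1}=\operatorname{sgn}(\beta)f_k$. Then
$$
N_{k+1}^{-1}\delta_{k+1}^{-5}\,B(f'_{k+1}e^\dagger+ef_{k+1}'^\dagger)=\varepsilon_kX_k. \tag{14}
$$

Let $t_k=T_k/\mu_k^2$ and $\tau_k=t_k+N_k^{-1/2}$. The transformation
$$
(\mathcal G_kw)(x,t)=\mu_ke^{i(N_kx-N_k^2t)}\,w\big(\mu_k(x-2N_k(t-\tau_k)),\,\mu_k^2t\big)
$$
is a symmetry of (2). It multiplies $L^2$ norms, and $L^1L^2$ norms of residuals, by $\mu_k^{1/2}$. Put
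$$
\rho_k=\mu_k\rho[W_k(T_k)],\qquad
b_k=\big(1-iN_{k+1}^{-1}B(\rho_{k+1})\big)(\mathcal G_kW_k)(0),\qquad
u_0=u_*+\sum_{k\ge1}b_k .
$$
The matrix factor in $b_k$ cancels in advance the mean rotation caused by packet $k+1$.

We have $\|b_k\|\lesssim\delta_k^{-5}$ and $\|b_k\|_{H^s}\lesssim N_k^s\delta_k^{-5}\le\delta_k$. Hence the data $u_0$ obtained in this way are dense in $H^s$.

For $n\ge2$ and $\alpha\in[-1,1]$, let $u^{n,\alpha}$ be the Schwartz solution with datum
$$u_*+\sum_{k<n}b_k+(1+i\varepsilon_n\alpha X_n)(\mathcal G_nW_n)(0).$$
These data tend to $u_0$ in $H^s$, uniformly in $\alpha$. All constants below are independent of $k,n,\alpha$.

Put $P_k=\varphi(8D/N_k)$, $v_n=u^{n,\alpha}$ and $v_{k-1}=P_kv_k=P_ku^{n,\alpha}$. Lemma 3 applies to $v_k$, with parameters $N_k,\tau_k$, successively for $k=n,\dots,1$. Its three hypotheses hold for the following reasons.

* The residual of $v_k$ is zero for $k=n$. Otherwise (9) bounds it by $N_{k+1}^{-9/10}\le N_k^{-2}$.
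* By (8), $\|v_k\|_*\lesssim\delta_k^{-25}\ll N_k^{1/1600}$.
* Up to $O(N_{k+1}^{-3})$, $v_k(0)$ consists of the $k$-th summand of the datum and $u_*+\sum_{j<k}b_j$. These are packets of radius $N_k^{1/100}$ at frequencies $N_k$ and $0$.

From now on $\ell_k,h_k$ denote the two parts of $v_k$ given by Lemma 3. Define continuous functions of $\alpha$ by
$$
a_{n+1}=\alpha,\qquad a_k=\delta_k^5\operatorname{Re}\big\langle(\rho[h_k(t_k)]-\rho_k)e,\,f_k'\big\rangle .
$$

### 6.2. Transmission along the chain

**Lemma 5.** *If $|a_j|\le1$ for all $k<j\le n+1$, then*
$$
|a_k-2a_{k+1}|\le\delta_k^{1/2},\qquad
\big|\delta_k^5(\rho[h_k(t_k)]-\rho_k)-a_k(f_k'e^\dagger+ef_k'^\dagger)\big|\le\delta_k^{1/2}. \tag{15}
$$

*Proof.* We use downward induction on $k$. Write $\delta=\delta_k$, $\varepsilon=\varepsilon_k$, $a=a_{k+1}$, $\delta_+=\delta_{k+1}$ and $N_+=N_{k+1}$. Note that $\varepsilon\ge N_+^{-1}$. For $k<n$ put
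$$
K=N_+^{-1}B\big(\rho[h_{k+1}(t_{k+1})]\big),\qquad K'=N_+^{-1}B(\rho_{k+1})+\varepsilon aX_k .
$$
By (14) and the induction hypothesis,
$$|K|+|K'|\lesssim\varepsilon\delta_+^{-5},\qquad|K-K'|\lesssim\varepsilon\delta_+^{1/2}.$$
For $k=n$ put $K'=0$.

i) *An approximate solution.* Let $\Omega=\delta^{-1/100}$, which equals $N_{k-1}$ when $k\ge2$. The function $(1+iK')(u_*+\sum_{j<k}b_j)$ is supported in $|x|\le\Omega$, and its $j$-th derivative is $O(\Omega^{j+1})$.

Let $Y$ be the Taylor polynomial in $t$, of degree $m$, of the formal solution with this datum. It has the same support, and its coefficient of $t^j$ is $O(\Omega^{2j+1})$. Since $\Omega^2t_k\le\delta$, on $[0,t_k]$ we have
$$|Y|\lesssim\Omega,\qquad\|\mathcal DY+\mathcal N(Y)\|\lesssim\Omega^4\delta^m\le\varepsilon .$$

Set $Z=Y+\mathcal G_kZ_{k,a}$ and $d=v_k-Z$. For $t\le t_k$, the second summand of $Z$ is supported in $x\le-N_k^{1/2}$. The two supports are disjoint, so the residuals add.

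ii) *The collision.* Let $t^+=t_{k+1}+2N_+^{-1/2}$ if $k<n$, and $t^+=0$ if $k=n$. We claim that
$$\|d(t^+)\|=O(\varepsilon\delta^{-2}). \tag{16}$$
For $k=n$ this is (12), because $\mu_k^{1/2}\delta^{3/2}=\delta^{-2}$.

Let $k<n$ and $b=u_*+\sum_{j\le k}b_j$, so that $\|b\|_{H^2}\le N_k^3$. By (12) and the definition of $b_k$, we have $Z(0)=(1+iK')b+O(\varepsilon\delta^{-2})$. Hence
$$d(0)=-iKb+O(\varepsilon\delta^{-2}).$$
On $[0,t^+]$, the residual of $Z$ is $O(\varepsilon\delta^{-2})$ in $L^1L^2$. Both $v_k$ and $Z$ have $L^4L^\infty$ norm at most $N_k$ there. Moreover $(t^+)^{1/2}\le\delta_+^6$. From (7) and (9) we get
$$\|d\|\lesssim\varepsilon\delta_+^{-5}N_k\ \text{ on }[0,t_{k+1}],\qquad
\|d\|\lesssim N_+^{-9/10}\ \text{ on }[t_{k+1},t^+].$$
So the contribution of $\mathcal N(v_k)-\mathcal N(Z)$ to Duhamel's formula is at most a constant times
$$\varepsilon\delta_+N_k^3+N_k^2N_+^{-23/20}\ll\varepsilon .$$
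Using (9) and (10) for the residual of $v_k$, we find
$$d(t^+)=iK\big(v_k(t_{k+1})-e^{it^+\partial_x^2}b\big)+O(\varepsilon\delta^{-2}).$$
The bracket is $O(\delta_+^6N_k^3)$, again by (7) and (9). This proves (16).

iii) *The amplification.* Put $r=\mathcal G_k^{-1}d$ and $\tilde Z=\mathcal G_k^{-1}Z$. We work in the rescaled time $t\in[\mu_k^2t^+,T_k]$. By (16), initially $\|r\|=O(\varepsilon\delta^{3/2})$. By (9), (12) and step i), the forcing in the equation for $r$ has $L^1L^2$ norm $O(\varepsilon\delta^{3/2}e^t)$ on a unit interval near $t$.

In the identity
$$\mathcal N(\tilde Z+r)-\mathcal N(\tilde Z)=\{\tilde Z+r,\tilde Z+r,r\}+\{\tilde Z,\tilde Z,r\}+\{\tilde Z,r,\tilde Z\}+\{r,r,\tilde Z\},$$
the first two terms are Hermitian matrices applied to $r$. They do not change $\|r\|$. On the support of $Z_{k,a}$, formula (11) and $\{e,r,e\}=\langle e,r\rangle e$ give
$$|\{\tilde Z,r,\tilde Z\}|\le(1+O(\delta))|r| .$$
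Elsewhere $|\tilde Z|\lesssim\Omega/\mu_k\ll1$. Therefore
$$\frac d{dt}\|r\|\le\big(1+O(\delta)+C\|r\|_{L^\infty}\big)\|r\|+\|\text{forcing}\| .$$
The leading rate $1$ is the same as the growth rate of the signal in Lemma 4.

As long as $\|r\|\le\delta$, the Strichartz estimate on unit intervals gives $\int\|r\|_{L^\infty}dt\lesssim\delta T_k\ll1$. Gronwall's inequality then gives
$$\|r(t)\|=O(\varepsilon\delta^{3/2}e^t)=O(\delta^{9/2}),$$
which closes the continuity argument.

In the original variables, $\|d(t_k)\|=O(\delta)$. By (P2), $h_k(t_k)=(\mathcal G_kZ_{k,a})(t_k)+O(\delta)$ in $L^2$. The main term has norm $O(\delta^{-5})$, so (13) yields
$$\delta^5(\rho[h_k(t_k)]-\rho_k)=2a(f_k'e^\dagger+ef_k'^\dagger)+O(\delta).$$
This implies (15). ∎

### 6.3. Passage to the limit

Suppose $a_{k+1}$ maps a closed interval of parameters $\alpha$ onto $[-1,1]$, and $|a_j|\le1$ on it for all $j>k$. This is true for $k=n$. By (15), $a_k$ takes values above $1$ and below $-1$ on that interval. It therefore maps a closed subinterval onto $[-1,1]$. By induction, for every $\varsigma\in[-1,1]$ and every $n$ there is an $\alpha_n$ with $a_1=\varsigma$.

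It remains to prove compactness. For $j\le n$,
$$u^{n,\alpha}=(\ell_j+h_j)+(v_j-\ell_j-h_j)+\sum_{j<k\le n}(1-P_k)v_k. \tag{17}$$
In $C([0,1];H^s)$, the second term is at most $N_j^{-9/10}$. The $k$-th summand is $\lesssim N_k^s\delta_k^{-5}\le\delta_k$.

By (7) and (9), $e^{-it\partial_x^2}v_j(t)$ lies within $N_{j+1}^{-9/10}$ of a bounded subset of $C^{1/2}([0,1];L^2)$ that depends only on $j$. The function $\ell_j+h_j$ is obtained from it by a fixed compact operator followed by the free flow. Since $j$ is arbitrary, the Arzelà–Ascoli theorem shows that the family $\{u^{n,\alpha}\}$ is totally bounded in $C([0,1];H^s)$.

Let $u^\varsigma$ be a subsequential limit of $u^{n,\alpha_n}$. Then $u^\varsigma(0)=u_0$.

The convergence also holds in $L^6_{\rm loc}$. Each $v_j=P_{j+1}u^{n,\alpha_n}$ converges there by Bernstein's inequality. For the tail of (17), write
$$(1-P_k)v_k=h_k+(1-P_k)(v_k-\ell_k-h_k).$$
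The last term is $O(N_k^{-9/10})$ in $L^6$, by (6) and (9). We have $|h_k|\lesssim N_k^{1/100}$. On a fixed bounded $x$-interval, $h_k$ is negligible except for a time $O(N_k^{-99/100})$. Its $L^6$ norm there is thus $O(N_k^{-1/7})$, and the tails are uniformly small. Hence $u^\varsigma$ solves (2) in distributions.

Finally, $a_1$ is a continuous functional of $P_2u(t_1)\in L^2$, and this functional does not depend on $n$. Its value on $u^\varsigma$ is $\varsigma$. The solutions $u^\varsigma$, $\varsigma\in[-1,1]$, are therefore pairwise different. This proves Theorem 2, and with it Theorem 1. ∎

## 7. Conclusions and discussion

For every $F$, the Manakov model and the **BD.I** model are the only condensates with $g_{2F}<0$ whose flow extends continuously below $L^2$. For these two, the extension exists for all $s>-1/2$. For every other coupling, however close to them, $L^2$ is the exact threshold in the Sobolev scale. For $F=2$ and $c_0+4c_2<0$, the two exceptional cases are $c_2=c_4=0$ and the model $c_2=0$, $c_0=-2c_4$ of [5].

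The construction shows where integrability intervenes. The rotation transmitted in a collision is proportional to $\beta$, and the gain of the amplifier is proportional to $(1-\beta)^2$. In the integrable models one of these vanishes in every transverse eigendirection.

The theorems also settle the system
$$iu_t+u_{xx}+(|u|^2+\beta|v|^2)u=0,\qquad iv_t+v_{xx}+(\beta|u|^2+|v|^2)v=0,$$
which has property (b) exactly for $\beta\in\{0,1\}$. Christ [20] obtained non-uniqueness for the periodic scalar equation with a generalized interpretation of the nonlinearity. Here the nonlinearity is locally integrable, and every solution is a limit of exact smooth ones.

Two limitations remain. The case $g_{2F}\ge0$ is not covered, since Lemma 4 relies on modulational instability. In the integrable cases we proved convergence in $H^{s'}_{\rm loc}$ for $s'<s$, which is enough for Theorem 1 but weaker than the convergence in $H^s$ known for the scalar equation [12].
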